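# DYNAMIC EXPONENT OF THE PERIODIC DIMER COVERING AND OF SQUARE ICE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Henley showed that the flip dynamics of dimer coverings of the periodic $L\times L$ square lattice, at zero winding, has a relaxation time of at least order $L^2$. This paper proves the upper bound $O(L^2\ln^6L)$, so the dynamic exponent is exactly 2, as he predicted. The same proof gives exponent 2 for square ice and for the zero-temperature three-state Potts antiferromagnet, and it also covers fixed flat boundaries. In addition, the diffusion constant of the mean height is shown to be of order $L^{-2}$, with no logarithmic factor.

## I. INTRODUCTION

Many constrained lattice models are equivalent to rough interfaces. Under local Monte Carlo moves such an interface should relax diffusively, so that its relaxation time obeys $\tau(L)\sim L^z$ with $z=2$. Henley [1] derived this from a continuum theory for dimer coverings of the periodic square lattice. For the lattice model he obtained one side of it, $\tau\ge cL^2$, along with an upper bound on the kinetic coefficient $\Gamma$. The inequality $z\ge2$ has since been extended to many frustration-free systems [2].

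Upper bounds on $\tau$ are harder. Polynomial bounds for dimers and square ice in simply connected regions are due to Luby, Randall and Sinclair [3] and to Randall and Tetali [4]. For honeycomb dimers, Wilson's work [5] led to a mixing time $O(L^2\ln^{12}L)$ for planar boundary heights [6], and recently to $L^{2+o(1)}$ in the hexagon [7].

The closest earlier result is that of Laslier and Toninelli [8], who proved mixing in time $L^{2+o(1)}$ for square-lattice dimers with fixed, almost planar boundary heights. The proofs in Refs. [6–8] squeeze the interface between barriers anchored at the boundary, and the periodic model has no such anchor. I know of no earlier proof that $z=2$ for the periodic dimer model, or for square ice in any geometry.

This paper has three aims. Throughout, $c$ and $C$ are positive constants independent of $L$.

(i) For periodic dimer coverings with zero winding, I prove

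$$\frac{L^2}{2\pi^2}\le\tau(L)\le CL^2(\ln L)^6. \tag{1}$$

The upper bound also holds for the $L\times L$ square with open boundaries, where it sharpens the bound on $\tau$ implied by Ref. [8].

(ii) For periodic square ice with zero winding, which is not a free-fermion model, I prove

$$\frac{L^2}{2\pi^2}\le\tau(L)\le CL^2(\ln L)^9. \tag{2}$$

(iii) In both models the mean height has a diffusion constant $2\Gamma(L)/L^2$, and I prove

$$c\le\Gamma(L)\le C. \tag{3}$$

The lower bounds on $\tau$ and the upper bound on $\Gamma$ come from Henley's argument. The opposite bounds are the new results.

The rest of this section fixes the definitions. Section II treats an interface confined to a thin horizontal slab. Section III, the main new step, removes the confinement by resampling slabs at all heights. Section IV concerns the height-shift mode. The only static input is a tail bound for height differences, given in the Appendix.

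### A. Height representation

Heights live on the $N=L^2$ sites $r=(x,y)$ of a periodic square lattice, with $L\ge6$ even. Each model is specified by an integer $\kappa$, residues $h_0(r)$ modulo $\kappa$, and a set of arrows between neighboring sites.

*Dimers.* Here $\kappa=4$. Arrows run from $r$ to $r\pm e_x$ if $x+y$ is even, and to $r\pm e_y$ if it is odd. The residue is $0,1,2,3$ when $(x,y)$ is respectively (even, even), (odd, even), (odd, odd), (even, odd).

*Ice.* Here $\kappa=2$, every bond carries both arrows, and $h_0=x+y$.

A *height function* is a periodic integer function $h\equiv h_0 \pmod\kappa$ such that

$$h(r')\le h(r)+1\quad\text{for every arrow } r\to r'. \tag{4}$$

An arrow is *tight* if equality holds and *slack* otherwise. For ice, (4) says that neighboring heights differ by $\pm1$. For dimers, the four arrows around a unit square form a cycle, so exactly one is slack, with step $-3$. The slack arrows cross the dimers of a zero-winding covering of the dual lattice, as in Ref. [1].

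A *microstate* is a height function modulo the global shift $h\to h+P$. Dimer coverings have $P=4$ and ice has $P=2$. Two spin models are included by changing $P$:

- With $\kappa=4$ and $P=8$, the spins $(-1)^{(h-h_0)/4}$ are the zero-winding ground states of the fully frustrated Ising model.
- With $\kappa=2$ and $P=6$, the colors $h \bmod 3$ are those of the three-state Potts antiferromagnet.

It helps to picture $h$ as a pile of cubes. A *cube* is a pair $(r,\ell)$ whose *level* $\ell$ is congruent to $h_0(r)$. It is *filled* if $\ell\le h(r)$. The cube $(r,\ell)$ *supports* $(r',\ell+1)$ if $r\to r'$. Then (4) says that every support of a filled cube is filled.

The pointwise maximum $\vee$ and minimum $\wedge$ of two height functions are height functions. Hence Daykin's inequality for distributive lattices [9] applies: for finite sets $\mathcal X,\mathcal Y$ of height functions,

$$|\mathcal X|\,|\mathcal Y|\le|\mathcal X\vee\mathcal Y|\,|\mathcal X\wedge\mathcal Y|. \tag{5}$$

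Here $\mathcal X\vee\mathcal Y=\{h\vee g:h\in\mathcal X,\ g\in\mathcal Y\}$, and likewise for $\wedge$.

### B. Dynamics

A *flip* changes one height by $\pm\kappa$, and every flip that respects (4) occurs at unit rate. For dimers this is the rotation of two parallel dimers, with the time unit of Ref. [1]. For the spin models it is a single-spin update.

Let $Z$ be the number of microstates and $\langle\cdot\rangle$ the uniform average. The matrix $\mathcal W$ of the master equation has the quadratic form

$$\mathcal E(f)=\langle f^*\mathcal Wf\rangle=\frac1Z\sum_{\rm flips}|\Delta f|^2,$$

where a flip and its reverse are counted as one. The relaxation time $\tau$ is the inverse of the second smallest eigenvalue of $\mathcal W$. Equivalently, it is the least constant such that ${\rm Var}\,f\le\tau\,\mathcal E(f)$ for all $f$.

### C. Quantum dimer model

At the Rokhsar–Kivelson point the quantum dimer Hamiltonian equals $\mathcal W$ [10, 1]. So (1) places its excitation gap in the zero-winding sector between $cL^{-2}(\ln L)^{-6}$ and $2\pi^2L^{-2}$.

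## II. RELAXATION IN A THIN SLAB

Let $h^-\le h^+$ be height functions whose cubes differ only within $R$ consecutive levels. Put $\mathcal A=\{h:h^-\le h\le h^+\}$, and let $f_{\mathcal A}$ be the mean of a real function $f$ over $\mathcal A$. This section proves

$$\sum_{h\in\mathcal A}\big(f(h)-f_{\mathcal A}\big)^2\le\tau_R\sum_{\text{flips in }\mathcal A}(\Delta f)^2,\qquad \tau_R=32NR^6. \tag{6}$$

The ideas in this section come from earlier work. The tower moves and their drift property are from Ref. [3], and the comparison with flips is from Ref. [4]. The observation that the volume between two coupled interfaces fluctuates at a rate proportional to itself is from Ref. [8]. I give a full proof because (6) is needed without a lateral boundary, and for both models.

### A. Tower moves

For dimers, call the arrows along $+e_x$ and $+e_y$ *track* arrows and the others *side* arrows. For ice, use four track systems, each consisting of all arrows in one direction. In each system, every site has one incoming and one outgoing track arrow.

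Following track arrows upward partitions the cubes into *chains*, each with one cube on every level. Let $X_p(h)$ be the highest filled level of chain $p$. If the other chains of its system are held fixed, $X_p$ can range over an interval $[a_p,b_p]$. The upper end is set by the available supports, and the lower end by the filled cubes that $p$ must support. Both ends are nondecreasing functions of $h$.

A *tower move* of length $j$ changes one $X_p$ by $\pm j$ within this interval. It is a succession of $j$ flips. Give it the rate

$$u(j)=1/j,\qquad\text{except that } u(1)=1/2 \text{ for ice}. \tag{7}$$

These rates are symmetric and nonincreasing in $j$. Summed over track systems, each single flip has rate at least 1.

Call $ju(j)$ the *weight* of a move. The mean rate of change of the volume (the number of filled cubes) is

$$v(h)=(\text{weight of all upward moves})-(\text{weight of all downward moves}).$$

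### B. Drift of the volume

In the absence of constraints,

$$v(h)=0\quad\text{for every } h. \tag{8}$$

*Dimers.* Every move has weight 1. Cut the tracks at their slack arrows into maximal tight runs $r_1\to\dots\to r_n$. Each track is cut somewhere, since $h$ is periodic. Also $n\ge2$, since consecutive track arrows lie on a common square.

Let $I_i=1$ if the side arrow entering $r_i$ is slack, and $O_i=1$ if the side arrow leaving $r_i$ is slack. Otherwise these variables are 0. An upward move raises an initial segment of a run on which $I_i=1$. A downward move lowers a final segment on which $O_i=1$.

The square containing $r_i\to r_{i+1}\to r_{i+2}$ is completed by the side arrow leaving $r_{i+2}$ and the one entering $r_i$. Each square has exactly one slack arrow, so

$$I_i+O_{i+2}=1\quad(1\le i\le n-2),\qquad I_{n-1}=I_n=O_1=O_2=0.$$

The two side arrows at a site also share a square. Thus $I_i+O_i\le1$, which gives $I_{i+2}\le I_i$.

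Let $\alpha$ be the first odd index, and $\beta$ the first even index, with $I_i=0$. The run admits $\min(\alpha,\beta)-1$ upward moves and $n-\max(\alpha,\beta)$ downward moves. Moreover $\sum I_i=(\alpha+\beta-3)/2$ and $\sum O_i=n-2-\sum I_i$. The contribution of the run to $v$ is therefore

$$\alpha+\beta-1-n=\sum_i I_i-\sum_iO_i .$$

Every slack side arrow enters one site and leaves one site, so the sum over all runs vanishes.

*Ice.* Let $\nabla^2h(r)=\sum_{r'}[h(r')-h(r)]$, summed over the four neighbors. An upward move raises a straight ascending row $r_1,\dots,r_j$. Here $r_1$ is a local minimum, and every neighbor of $r_i$ other than $r_{i-1}$ is higher than $r_i$. Sort the moves by their last site $r=r_j$.

- If $r$ has four higher neighbors, there are four moves of length 1, with total weight 2.
- If $r$ has exactly three, the direction $e$ is fixed by the lower neighbor $r-e$. The transverse neighbors of $r-e$ have height at least $h(r)$, so $r-e$ also has at least three higher neighbors. Continuing downhill, we reach a local minimum. Thus exactly one move ends at $r$, and its weight is 1.
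- Otherwise no move ends at $r$.

The upward weight at $r$ is therefore $\frac12(\nabla^2h)_+$, where the subscript denotes the positive part. Likewise the downward weight is $\frac12(-\nabla^2h)_+$. Hence $v=\frac12\sum_r\nabla^2h=0$, and (8) is proved.

Now reject all moves that leave $\mathcal A$. An upward move is rejected exactly when its highest cube is empty in $h^+$. The rejected upward weight is thus

$$\sum_p\big(b_p-X_p(h^+)\big)_+\quad\text{(dimers)},\qquad \frac12\sum_{r:\,h(r)=h^+(r)}\big(\nabla^2h(r)\big)_+\quad\text{(ice)}.$$

Both expressions are nondecreasing functions of $h\in\mathcal A$. In the same way, the rejected downward weight is nonincreasing. By (8), the constrained drift therefore satisfies

$$v_{\mathcal A}(h')\le v_{\mathcal A}(h)\quad\text{whenever } h\le h'. \tag{9}$$

### C. Coupling bound

Run two copies $h\le h'$ of the constrained tower dynamics. For a given chain, let the positions be $X\le X'$ and the allowed intervals be $[a,b]$ and $[a',b']$. Then $a\le a'$ and $b\le b'$. Couple the jumps as follows:

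- For $X'<y\le b$, both copies jump to $y$ at rate $u(y-X)$.
- For $a'\le y<X$, both copies jump to $y$ at rate $u(X'-y)$.
- All remaining rate goes into jumps of one copy alone.

The remaining rates are nonnegative because $u$ is nonincreasing. Every jump preserves the order, and copies that coincide stay together.

Let $V\le NR$ be the number of *excess* cubes, meaning those filled in $h'$ but not in $h$. Call an excess cube *exposed* if it supports no other excess cube. It then supports no filled cube of $h'$ at all, so the upper copy alone removes it at rate at least 1.

Every excess cube leads to an exposed one by a sequence of $i$ support steps, with $0\le i<R$. At most $(i+1)^2$ cubes lie $i$ such steps below a given cube. Hence there are at least $V/R^3$ exposed cubes.

For a jump from $V>0$ to $\tilde V$, we have the identity

$$\sqrt{\tilde V}-\sqrt V=\frac{(\tilde V-V)-(\sqrt{\tilde V}-\sqrt V)^2}{2\sqrt V}.$$

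Sum this over jumps with their rates. The terms $\tilde V-V$ contribute at most zero, by (9). Each exposed cube contributes a square of at least $1/(4V)$. So the generator $\mathcal L$ of the coupled process obeys

$$\mathcal L\sqrt V\le-\frac1{8R^3\sqrt V}\le-\frac{\sqrt V}{8NR^4}. \tag{10}$$

Let $f$ be a nonconstant eigenfunction of the constrained tower dynamics, with decay rate $\mu$. Start the copies from $h^-$ and from a state where $f$ differs from $f(h^-)$. The mean of $f(h'_t)-f(h_t)$ is then a nonzero multiple of $e^{-\mu t}$. Its size is also at most $2\max|f|$ times the mean of $\sqrt{V_t}$. By (10), $\mu\ge1/(8NR^4)$.

It remains to return to flips. By the Cauchy–Schwarz inequality and $ju(j)\le1$, the term $u(j)(\Delta f)^2$ of a tower move is at most the sum of $(\Delta f)^2$ over its flips. A flip belongs to at most $R^2$ moves in each of at most four systems. The quadratic form of the tower dynamics is thus at most $4R^2$ times that of the flips, which proves (6).

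## III. RELAXATION OF THE WHOLE INTERFACE

An unconfined interface can span of order $L$ levels, so (6) alone gives a poor bound. Such configurations are rare, but they would dominate $\tau$ if they were long-lived. This section excludes that possibility.

### A. Slab updates

Let $M=\max h$ be the highest level containing a filled cube. Let $m=\min h+\kappa-1$ be the highest completely filled level. Define the *width* $H=M-m\ge0$.

Choose a positive multiple $\rho$ of $P$ such that, in equilibrium,

$${\rm Prob}(H>\rho)\le1/10. \tag{11}$$

I will show that

$$\tau\le CN\rho^6. \tag{12}$$

By the Appendix, one can take $\rho=O(\ln L)$ for dimers and $\rho=O(\ln^{3/2}L)$ for ice. So (12) gives the upper bounds in (1) and (2).

Set $R=30\rho$ and $k=R/P\ge30$. For each multiple $n$ of $P$, *slab $n$* consists of the levels $n+1,\dots,n+R$. The *$n$-class* of $h$ is the set of height functions that agree with $h$ on all cubes outside this slab. It is a set $\mathcal A$ of the kind treated in Sec. II.

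Let $\Pi_n$ denote averaging over the $n$-class, and put

$$\mathcal S=\sum_n(1-\Pi_n).$$

This describes a dynamics in which each slab is resampled at unit rate. Only finitely many terms act on a given $h$. The sum commutes with the shift by $P$, so it acts on functions of the microstate.

Summing over microstates and all $n$ is the same as summing over all height functions with $n=0$. For functions $g,g'$ of the microstate this gives

$$Z\langle g'\mathcal Sg\rangle=\sum_h g'(h)\,[(1-\Pi_0)g](h),$$

so $\mathcal S$ is symmetric. Apply (6) to each $0$-class. A flip between microstates has exactly $k$ representatives whose cube lies in slab 0. Therefore

$$\langle g\mathcal Sg\rangle\le k\,\tau_R\,\mathcal E(g). \tag{13}$$

### B. Erosion of the top levels

Suppose that $m(h)<n$ and $M(h)\le n+R$, and let $\mathcal A$ be the $n$-class of $h$. Then, whatever the shape of the interface below the slab,

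$$\text{at most one tenth of }\mathcal A\text{ has } M>n+3\rho. \tag{14}$$

To prove this, pick an empty cube $(r_0,n)$ of $h$. Consider all height functions $g$ with $g(r_0)=n+\rho$. They represent each interface once up to a global shift, so their widths have the equilibrium distribution.

If such a $g$ has $H\le\rho$, then

$$m(g)\ge n,\qquad M(g)\le n+2\rho+\kappa-1\le n+3\rho.$$

Define $\mathcal Y=\{g:g(r_0)=n+\rho,\ m(g)\ge n\}$. By (11), at most one tenth of $\mathcal Y$ has $M>n+3\rho$.

Let $\mathcal X$ be the part of $\mathcal A$ with $M>n+3\rho$. Taking the minimum with a member of $\mathcal Y$ changes nothing outside the slab, so $\mathcal X\wedge\mathcal Y\subset\mathcal A$. Every member of $\mathcal X$ is lower than $n$ at $r_0$, so $\mathcal X\vee\mathcal Y$ lies in the part of $\mathcal Y$ with $M>n+3\rho$. Now (5) gives $|\mathcal X||\mathcal Y|\le\frac1{10}|\mathcal Y||\mathcal A|$, which is (14).

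The same argument applies upside down. If $M(h)>n+R$ and $m(h)\ge n$, then at most one tenth of the class has $m<n+R-3\rho$.

### C. Bound on the relaxation time

Call slab $n$ an *upper* slab if $n\le M\le n+R$, and a *lower* slab if $n\le m\le n+R$. Only upper slabs can change $M$, and only lower slabs can change $m$. There are $k$ or $k+1$ of each kind.

Consider an upper slab with $m<n$, and write $\xi=(M-n)/R$. By (14),

$$\frac{\Pi_ne^{M/R}}{e^{M/R}}\le\big(0.9\,e^{0.1}+0.1\,e\big)e^{-\xi}\le1.27\,e^{-\xi}.$$

The values of $\xi$ lie in $[0,1]$ with spacing $1/k$, so $\sum e^{-\xi}\le1+(1-e^{-1})k$. If every upper slab has $m<n$, it follows that

$$\frac{\mathcal Se^{M/R}}{e^{M/R}}\ge k-1.27\,(1+0.633\,k)\ge\frac k8. \tag{15}$$

Likewise, $e^{-m/R}$ satisfies (15) if every lower slab has $M>n+R$.

Put $\Phi=e^{H/R}$, which is a function of the microstate. If $H>R$, both conditions hold and no slab is of both kinds, so $\mathcal S\Phi/\Phi\ge k/4$. If $H\le R$, at most $2(k+1)$ slabs can increase $H$, each by at most $R$. In that case $\mathcal S\Phi/\Phi\ge-2(k+1)(e-1)\ge-4k$. Altogether,

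$$\frac{\mathcal S\Phi}{\Phi}\ge\frac k4-\frac{17k}4\,\mathbf 1_{H\le R}. \tag{16}$$

I now use the Lyapunov-function method of Ref. [11]. For any two states,

$$\Big(\frac{g^2}{\Phi}-\frac{g'^2}{\Phi'}\Big)(\Phi-\Phi')\le(g-g')^2 .$$

Summing with the symmetric rates of $\mathcal S$ gives $\langle g^2\,\mathcal S\Phi/\Phi\rangle\le\langle g\mathcal Sg\rangle$. With (13) and (16), this yields

$$\langle g^2\rangle\le4\tau_R\,\mathcal E(g)+17\,\langle g^2\mathbf 1_{H\le R}\rangle. \tag{17}$$

For the last term, use the set $\mathcal A_0=\{h:m\ge0,\ M\le2R\}$, which has thickness $2R$. Given $f$, take $g=f-f_{\mathcal A_0}$. A microstate with $H\le R$ has at least $k$ representatives in $\mathcal A_0$, while a flip has at most $2k$. Hence (6) gives

$$\langle g^2\mathbf 1_{H\le R}\rangle\le2\tau_{2R}\,\mathcal E(f).$$

Since ${\rm Var}f\le\langle g^2\rangle$, we conclude that $\tau\le4\tau_R+34\tau_{2R}$. This proves (12).

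### D. Fixed boundaries

Now freeze the heights on any nonempty set of sites, at admissible values in $[-\rho,\rho]$. The microstates are the height functions with these values, and (11) still refers to the periodic model. The bound (12) continues to hold, as follows.

Define the classes with the frozen heights held fixed. Then (6) and (13) are unchanged. If $M>2R$, every upper slab has $n>R$. In that case $m<n$, and every member of $\mathcal Y$ lies above the frozen values, so the proofs of (14) and (15) apply. If $M\le2R$, we have the trivial bound $\mathcal Se^{M/R}\ge-2k\,e^{M/R}$. In both cases

$$\mathcal Se^{M/R}\ge\frac k8\,e^{M/R}-16k,$$

and the same holds for $e^{-m/R}$.

Take $\Phi=e^{M/R}+e^{-m/R}$, which is at least 2. Then $\mathcal S\Phi/\Phi\ge k/8-32k/\Phi$. This is at least $k/16$ when $\Phi\ge512$, and it is always at least $-16k$. The states with $\Phi<512$ have $m\ge-7R$ and $M\le7R$. The argument of Sec. III C now gives

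$$\tau\le16\tau_R+257\tau_{14R}\le CN\rho^6 .$$

For example, freeze the dimer heights at $0,1,0,1,\dots$ along the row $y=0$, and at $0,-1,0,-1,\dots$ along the column $x=0$. No dimer can cross either line. The microstates are then exactly the coverings of the $L\times L$ square with open boundaries.

## IV. HEIGHT-SHIFT MODE

Return to the periodic model and let $\bar h=N^{-1}\sum_rh(r)$. A flip changes $\bar h$ by $\pm\kappa/N$, and there are at most $NZ/2$ flips.

### A. Variational bound

Henley's trial function is $\phi=\exp(2\pi i\bar h/P)$. Translate the lattice by $(1,1)$ for dimers, or by $(1,0)$ for ice, and add $\kappa/2$ to all heights. This permutes the microstates and multiplies $\phi$ by $e^{i\pi\kappa/P}\ne1$. Thus $\langle\phi\rangle=0$ and ${\rm Var}\,\phi=1$.

On the other hand, $\mathcal E(\phi)\le(N/2)(2\pi/N)^2$. This gives the lower bounds in (1) and (2).

### B. Kinetic coefficient

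Follow $\bar h$ continuously in time and define $\Gamma$, as in Ref. [1], by

$$\lim_{t\to\infty}t^{-1}\big\langle[\bar h(t)-\bar h(0)]^2\big\rangle=2\Gamma/N .$$

For tower moves on the honeycomb lattice the corresponding coefficient is known exactly [12]. For single flips there is no such formula. The difficulty is that successive flips are anticorrelated, which could make $\Gamma$ vanish as $L\to\infty$.

The drift of $\bar h$ under flips has equilibrium mean zero, and $\mathcal W$ is invertible on functions of mean zero. So there is a function $g$ of the microstate for which $\psi=\bar h+g$ has no drift. Then $\psi$ is a martingale and $g$ is bounded, so

$$\Gamma=\frac NZ\sum_{\rm flips}(\Delta\psi)^2. \tag{18}$$

This choice of $g$ minimizes the sum. Putting $g=0$ instead gives $\Gamma\le\kappa^2/2$.

For the lower bound I use Thomson's principle for electrical networks, with the upward tower moves as a trial current. (Upward moves of this kind also define stationary growth processes [13].) Orient each flip $e$ upward, and let $\omega(e)\ge1$ be the total weight of the upward tower moves that pass through it. By (8),

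$$\sum_e\omega(e)\,\Delta_eg=-\sum_{\rm microstates}g\,v=0 .$$

Hence $\sum_e\omega(e)\Delta_e\psi=(\kappa/N)\sum_e\omega(e)$. The Cauchy–Schwarz inequality and (18) give

$$\Gamma\ge\frac{\kappa^2\big(\sum_e\omega\big)^2}{NZ\sum_e\omega^2}. \tag{19}$$

Both sums are static quantities. Let $\Lambda(h,r)$ be the length of the longest directed path of tight arrows that starts or ends at $r$ or at a neighbor of $r$. A tight path of $s$ arrows produces a height difference $s$ within distance $s$. By (A1), (A2) and a union bound, ${\rm Prob}(\Lambda\ge s)$ decays faster than any power of $s$, uniformly in $L$ and $r$.

Suppose $e$ raises $h$ at $r$. A tower through $e$ extends at most $\Lambda$ cubes above $e$ and at most $\Lambda+1$ cubes below it. Thus $\omega(e)\le4(\Lambda+2)^2$, and $\sum_e\omega^2\le CNZ$.

Next, follow tight arrows backward from $r$. Within $\Lambda$ steps one reaches a site with no tight incoming arrow, and such a site can be raised. Choose $s_0$, independent of $L$, with ${\rm Prob}(\Lambda\le s_0)\ge1/2$. The mean number of sites that can be raised is then at least $N/[2(2s_0+1)^2]$, so $\sum_e\omega\ge cNZ$.

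Inserting these two estimates in (19) gives $\Gamma\ge c$, which completes the proof of (3).

## V. DISCUSSION

### A. Summary

Equation (12) bounds the relaxation time by the area of the system times a power of the equilibrium width of the interface. It fixes $z=2$ for dimers, square ice and the two spin models of Sec. I A, all at zero winding.

The barrier method of Refs. [6, 8] needs fluctuation estimates for tilted interfaces, which for dimers come from the exact solution. Slab updates need only the width of the untilted periodic model. This is why the proof reaches square ice.

I have not removed the logarithms from (1) and (2), so Henley's sharper prediction that $\tau$ is of order $L^2$ remains unproved. Equation (3) confirms that order for the diffusion of the mean height. Nonzero tilts are not treated here. Nor is the worst-case mixing time, which Ref. [8] does control for fixed boundaries.

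### B. Computational physics

In equilibrium, the normalized autocorrelation function of every observable is at most $e^{-t/\tau}$. Thus, within the zero-winding sector, no quantity in a local simulation of these models decorrelates more slowly than $L^2$ sweeps times a power of $\ln L$. The constants above were not optimized, and they are too large to serve as practical run lengths.

## APPENDIX: STATIC FLUCTUATIONS

Let $d$ be 2 plus the lattice distance between $r$ and $r'$. In equilibrium on the periodic lattice,

$${\rm Prob}\big(|h(r)-h(r')|\ge s\big)\le Cd^{\,C}e^{-s/8}\qquad\text{(dimers)}, \tag{A1}$$

$${\rm Prob}\big(|h(r)-h(r')|\ge s\big)\le Ce^{-cs/\sqrt{\ln d}}\qquad\text{(ice)}. \tag{A2}$$

Summing over all pairs of sites gives the values of $\rho$ used in Sec. III A.

### 1. Dimers

First allow all windings. I use a form of Lieb's transfer matrix [14]. In this subsection $(x,y)$ labels the vertices covered by the dimers.

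Place a particle on the vertical bond above $(x,y)$ if it holds a dimer and $x+y$ is even, or if it holds none and $x+y$ is odd. On crossing a row, a horizontal dimer moves a particle from its even vertex to its odd vertex. All other particles go straight.

On $n$ particles, the transfer matrix is therefore the matrix of $n\times n$ minors of $1+B$, where $B$ hops from each even vertex to its two neighbors. The hop across the periodic seam carries a factor $(-1)^{n-1}$, which cancels the sign of the cyclic permutation. In the next row $B$ is replaced by $B^T$.

The number of coverings with a given particle set on one layer of bonds is thus a principal minor of the positive definite matrix

$$A=[(1+B^T)(1+B)]^{L/2}.$$

There are two versions $A_\pm$, according to the seam sign.

Fourier transform over cells of two sites. The wavevectors $q\in(-\pi,\pi]$ have spacing $4\pi/L$, and the two seam signs give interleaved grids. The hopping amplitude is $1+e^{iq}$. So $A$ has eigenvalues $e^{\pm L\epsilon}$, where $\sinh\epsilon=\cos(q/2)$. The matrix $K=A(1+A)^{-1}$ has the blocks

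$$K(q)=\frac12+\frac{\tanh(L\epsilon/2)}{2\cosh\epsilon}\begin{pmatrix}\sinh\epsilon&e^{-iq/2}\\ e^{iq/2}&-\sinh\epsilon\end{pmatrix}. \tag{A3}$$

Since $\epsilon\ge c(\pi-|q|)$, we have $\sum_qe^{-L\epsilon}\le C$. Hence $\det(1+A)\le C\exp(L\sum_q\epsilon)$. The sums $\sum_q\epsilon$ over the two grids differ by $O(1/L)$, because $\epsilon$ is continuous and periodic and its derivative has bounded variation. For the appropriate grid, the coverings with $n=L/2$ already number at least $\exp(L\sum_q\epsilon)$. So the total number $Z_{\rm all}$ of coverings satisfies

$$\det(1+A_\pm)\le CZ_{\rm all}. \tag{A4}$$

Let $Y$ be the number of particles in an interval $J$ of even length. The height changes by $\pm4(Y-|J|/2)$ along $J$.

Weighting all particle sets by the principal minors of one matrix $A_\pm$ gives a determinantal process, with kernel $K$ and normalization $\det(1+A_\pm)$. In such a process $Y$ is distributed as a sum of independent Bernoulli variables [15]. Its mean is $|J|/2$, since the blocks (A3) have trace 1. Its variance is

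$$\sigma_J^2=\sum_{x\in J}(K-K^2)(x,x)+\sum_{x\in J,\ x'\notin J}|K(x,x')|^2 .$$

The first sum is at most $2\sum_qe^{-L\epsilon}\le C$. The entries of (A3) have total variation bounded uniformly in $L$, so summation by parts gives $|K(x,x')|\le C/{\rm dist}(x,x')$. Thus $\sigma_J^2\le C\ln|J|$ in general, and $\sigma_J^2\le C$ when $J$ is the whole row.

Since $e^t\le1+t+t^2$ for $|t|\le1$, the mean of $e^{\pm(Y-|J|/2)}$ in either process is at most $e^{\sigma_J^2}$. All principal minors are positive, so (A4) gives

$$\frac1{Z_{\rm all}}\sum_{\rm coverings}e^{|Y-|J|/2|}\le C|J|^C, \tag{A5}$$

with just a constant on the right when $J$ is the whole row. The same holds for columns. In particular, a bounded number of winding sectors contain at least half of all coverings.

It remains to show that the zero sector is the largest. (The limiting winding distribution is found in Ref. [16], but a short argument suffices here.) Let $Z_w$ count the coverings with winding $w\in4\mathbb Z^2$. Translation by one lattice unit shows that $Z_w=Z_{-w}$.

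Superpose two coverings with windings $w$ and $-w$. The result consists of doubled bonds and disjoint loops. Exchanging the coverings along any loop preserves the sum of their windings. The noncontractible loops are parallel, and each contributes $\pm4\nu$ to the difference of the windings, where $\nu$ is a primitive integer vector. An exchange reverses that sign.

The difference equals $2w$, so the number of noncontractible loops is even. Among the assignments of signs, a total of zero is the most frequent. Therefore $Z_wZ_{-w}\le Z_0^2$, and so $Z_0\ge cZ_{\rm all}$.

Consequently (A5) also holds for the average over the zero sector. Join $r$ to $r'$ along a row and then a column, noting that a leftover odd step changes the height by at most 3. Markov's inequality gives (A1).

### 2. Square ice

Duminil-Copin, Harel, Laslier, Raoufi and Ray [17, Theorem 1.1] proved that the uniform periodic height function of square ice satisfies

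$$\langle[h(r)-h(r')]^2\rangle\le C\ln d,$$

uniformly in $L$. An exponential tail then follows from log-concavity, a known property of such surfaces [18] that is easily derived from (5).

Let $\sigma=O(\sqrt{\ln d})$ be a positive even integer that is at least twice the root mean square difference. Fix the value of $h(r')$, and let $\mathcal C_j$ be the set of height functions with $h(r)-h(r')\ge j\sigma$.

Apply (5) to $\mathcal C_{j+1}$ and the shifted set $\mathcal C_{j-1}+\sigma$. The minima lie in $\mathcal C_j$ and the maxima lie in $\mathcal C_j+\sigma$. Hence

$$|\mathcal C_{j+1}|\,|\mathcal C_{j-1}|\le|\mathcal C_j|^2 .$$

By symmetry $\mathcal C_0$ has probability at least $1/2$. By Chebyshev's inequality $\mathcal C_1$ has probability at most $1/4$. So $\mathcal C_j$ has probability at most $2^{-j}$, which gives (A2).
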